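\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\new}[1]{\textsc{#1}}
\DeclareMathOperator{\Sing}{Sing}
\DeclareMathOperator{\Core}{Core}

\begin{document}

\title[Classifying compact convex sets]
{Classifying compact convex sets\\ without local convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By Keller's theorem, every infinite-dimensional compact convex subset of a
Fr\'echet space is homeomorphic to the Hilbert cube. We show that, without
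local convexity, the topological classification of compact convex sets is
exactly as hard as that of all compact metric spaces: every compactum~$X$
lies in a compact convex set~$K_X$ from whose topology it can be recovered,
and $K_X$ depends only on the topological type of~$X$. These sets are not
homogeneous, and they are not homeomorphic to non-trivial Cartesian products.
\end{abstract}
\maketitle

\section{Introduction}

\noindent From the work of Keller~\cite{Ke31} and Klee~\cite{Kl55} we know
that a compact convex subset of a Fr\'echet space is determined, up to
homeomorphism, by its dimension. In infinite dimension it is a Hilbert cube;
hence it is topologically homogeneous, and homeomorphic to its own square.
The classification now covers all closed convex subsets of Fr\'echet
spaces~\cite{BC11}. For compact convex sets in metric linear spaces that are
not locally convex, the classification problem has remained open. We settle
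it by attaching to each compactum~$X$ a compact convex set $K_X\supset X$,
in such a way that every homeomorphism $K_X\to K_{X'}$ carries $X$
onto~$X'$, and every homeomorphism $X\to X'$ arises in this way
(Theorem~\ref{th-main}). Thus there are continuum many topological types,
and homeomorphism of compact convex sets is a complete orbit equivalence
relation (Corollary~\ref{th-complexity}). In the locally convex setting this
degree of complexity is known for \emph{affine} homeomorphism~\cite{Sa16},
while the topology forgets everything but the dimension.

The weaker consequences of Keller's theorem fail as well. In
Example~\ref{ex-rigid} we find an infinite-dimensional compact convex set
with a point that no self-homeomorphism can move, and which does not split
topologically as a product.

The closest earlier results are two. Dobrowolski and
Toru\'nczyk~\cite{DT79} proved that an infinite-dimensional compact convex
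set is a Hilbert cube if and only if it is an absolute retract. Under local
convexity, this condition is checked as follows.
\begin{quotation}
Take a fine net $c_1,\dotsc,c_k$ in the set, and a partition of unity
$\lambda_1,\dotsc,\lambda_k$ with $\lambda_i$ supported near~$c_i$. Small
sets have small convex hulls, so $x\mapsto\sum_i\lambda_i(x)c_i$ is close to
the identity, and its range is finite-dimensional.
\end{quotation}
In general, small sets may have large convex hulls, and Cauty~\cite{Ca94}
constructed a $\sigma$-compact metric linear space that is not an absolute
retract. His example does not directly yield a compact convex one, since the
convex hull of a compact set need not be precompact. The compact convex set
without extreme points of Roberts~\cite{Ro77} turned out to be an absolute
retract~\cite{NSA97}; see also~\cite{KPR84,NAT97} for this circle of
problems. We know of no published compact convex set that is not an absolute
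retract, so we construct the one we need.

One such set, however, would say nothing about homogeneity or
classification. What we need is a way of confining the failure of the
retract property to prescribed places. We obtain it from a \emph{pair}
$K\subset A$ of compact convex sets in which $A$ is an absolute retract and
$K$ is not (Theorem~\ref{th-pair}). Both are inverse limits of spaces of
measures on a compact subset of Cauty's space. The bonding maps discard the
part of a measure that is spread too thinly, and they are so nearly affine
that the limit is convex. Given the pair, we take a convex Hilbert cube with
infinitely many faces modelled on~$A$, and we bevel each of these faces down
to~$K$. This leaves a null sequence of singular spots, which can be made to
accumulate on any compactum. The use of almost affine functions of
logarithmic type is in the tradition of Lawson~\cite{La70},
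Roberts~\cite{Ro77} and Ribe~\cite{Ri79}. The device of marking a compactum
by a sequence accumulating on it goes back to Pe\l czy\'nski~\cite{Pe65}.

\subsection*{Conventions and notations}

Vector spaces are real, \new{maps} are continuous, and a \new{compactum} is
a non-empty compact metrizable space. A metric linear space carries a
compatible \new{F-norm}~$|\cdot|$; what we use is that $|\cdot|$ is
subadditive and that $|tx|\le|x|$ for $|t|\le1$. A complete metric linear
space is an \new{F-space}. We write $Q$ for the Hilbert cube~$[0,1]^\N$.

AR and ANR stand for absolute retract and absolute neighbourhood retract,
in the class of metrizable spaces. We use the following standard facts
without further mention; see~\cite{Hu65}. Open subsets, retracts and finite
products of ANRs are ANRs. A metrizable space covered by open ANRs is an ANR
(Hanner). Convex subsets of metrizable locally convex spaces are ARs
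(Dugundji).

Measures are Borel measures, and $\|\cdot\|$ is the total variation norm.
Sets of measures always carry the weak$^*$ topology. A weak$^*$ compact set
of measures on a compactum embeds affinely in~$\R^\N$, by means of countably
many test functions.

\section{Admissible convex sets}

\noindent This section collects the general facts about convex sets that we
need. They are essentially known, and we include the short proofs. The only
deep result among them is Fact~\ref{th-cauty}, of which we use nothing but
the statement.

\begin{definition}
Let $C$ be a convex subset of a metric linear space~$E$, and let $Y$ be a
compactum. A map $Y\to E$ is \new{approximable in}~$C$ if it is a uniform
limit of maps of the form
\[
y\mapsto\sum_{i=1}^k\lambda_i(y)\,c_i
\]
where $c_1,\dotsc,c_k\in C$ and $\lambda_1,\dotsc,\lambda_k$ is a continuous
partition of unity on~$Y$. Following Klee~\cite{Kl60}, we call $C$
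\new{admissible} if the inclusion of every compactum $Y\subset C$ is
approximable in~$C$.
\end{definition}

Uniform limits of approximable maps are approximable, and a compact convex
set is admissible as soon as its identity is approximable in it.

\begin{lemma}\label{th-factor}
If a map from a compactum $Y$ to the closure $\overline C$ factors through
an ANR, then it is approximable in~$C$.
\end{lemma}
\begin{proof}
Write the map as $h\circ g$, with $g\colon Y\to Z$, $h\colon Z\to\overline C$
and $Z$ an ANR. As $Z$ is a retract of an open subset of a normed space, we
may assume that $Z$ is such an open set. Then $g$ is a uniform limit of maps
into compact polyhedra contained in~$Z$. So it is enough to approximate a
map $h\colon P\to\overline C$, where $P$ is a compact polyhedron, say of
dimension~$d$. Triangulate $P$ so that the image of each simplex has
diameter less than~$\delta$, and for each vertex $v$ pick $c_v\in C$ within
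$\delta$ of~$h(v)$. The simplexwise affine map with values $c_v$ has the
required form, and it is within $2(d+1)\delta$ of~$h$.
\end{proof}

The next lemma is due to Klee and Dobrowolski; see~\cite{Do85}.

\begin{lemma}\label{th-admissible}
A $\sigma$-compact convex set $C$ is an AR if and only if it is admissible.
\end{lemma}
\begin{proof}
An AR is admissible by Lemma~\ref{th-factor}. Conversely, let $C$ be
admissible and the union of compacta $Y_1,Y_2,\dotsc$. Let $Z_0$ be closed
in a metric space~$Z$, and consider a map $g\colon Z_0\to C$.

First we find, given $\epsilon>0$, a map $h\colon Z\to C$ with
$|h-g|\le\epsilon$ on~$Z_0$. Since maps into a simplex extend, for each $n$
there is $g_n\colon Z\to C$ with $|g_n-g|<2^{-n}\epsilon$ on~$g^{-1}(Y_n)$.
The complements in $Z$ of the sets
$\{z\in Z_0: |g_n(z)-g(z)|\ge2^{-n}\epsilon\}$ form an open covering. Take a
subordinate locally finite partition of unity $\{\lambda_n\}_n$, and put
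$h=\sum_n\lambda_ng_n$.

Now let $h_m$ be such a map for $\epsilon=2^{-m}$. Choose maps
$u_1\ge u_2\ge\dotsb$ from $Z$ to $[0,1]$, equal to $1$ on~$Z_0$, such that
$u_m(z)=0$ unless $|h_{m+1}(z)-h_m(z)|<2^{1-m}$ and $d(z,Z_0)<1/m$. The
partial sums of
\[
h_1+\sum_{m\ge1}u_m\,(h_{m+1}-h_m)
\]
are convex combinations of the maps~$h_m$. The series is a finite sum at
each point outside~$Z_0$, it converges to $g$ on~$Z_0$, and the convergence
is uniform. Its sum is therefore a map $Z\to C$ extending~$g$.
\end{proof}

\begin{fact}[\cite{Ca94}]\label{th-cauty}
There is a $\sigma$-compact metric linear space that is not an AR.
\end{fact}

\begin{corollary}\label{th-bad-compactum}
There are an F-space $E$ and a compactum $Y\subset E$ such that the
inclusion $Y\to E$ does not factor through any ANR.
\end{corollary}
\begin{proof}
Let $E$ be the completion of Cauty's space~$E_0$. By
Lemma~\ref{th-admissible}, the inclusion of some compactum $Y\subset E_0$ is
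not approximable in~$E_0$. Apply Lemma~\ref{th-factor} with $C=E_0$.
\end{proof}

Our convex sets will come with a topology before they come with an ambient
space. The following is a metrizable version of a theorem of
Lawson~\cite{La76}.

\begin{lemma}\label{th-embedding}
Let $C$ be a convex subset of a vector space. Suppose that $C$ has a compact
metrizable topology for which $(s,x,y)\mapsto sx+(1-s)y$ is continuous on
$[0,1]\times C\times C$. Then $C$ is affinely homeomorphic to a subset of an
F-space.
\end{lemma}
\begin{proof}
We may assume $0\in C$. Give $B=C-C$ the quotient topology from~$C\times C$.
The relation $x-y=x'-y'$ is closed, being equivalent to
$\frac12(x+y')=\frac12(x'+y)$. Hence $B$ is a compactum, and it contains $C$
as a subspace. Convex combinations and $b\mapsto-b$ are continuous on~$B$,
because continuous surjections between compacta are quotient maps. Transport
the topology to $kB$, for $k=1,2,\dotsc$, by scaling. The inclusions
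$kB\subset(k+1)B$ are continuous, hence closed embeddings.

Give the vector space $L=\bigcup_kkB$ the direct limit topology. Direct
limits of sequences of compacta commute with finite products~\cite{FT77},
and the operations $kB\times kB\to2kB$ and $[-k,k]\times kB\to k^2B$ are
continuous. So $L$ is a topological vector space. It is Hausdorff because
$\{0\}$ is closed, and it induces the given topology on~$B$.

Since $B\setminus\{0\}$ is Lindel\"of, there are balanced neighbourhoods
$U_1,U_2,\dotsc$ of $0$ whose intersection meets $B$ only in~$0$. As $B$ is
absorbing, the intersection is~$\{0\}$. Shrinking them, we may assume
$U_{k+1}+U_{k+1}\subset U_k$. They define a coarser, metrizable vector
topology, which agrees with the former on the compact set~$C$. Now pass to
the completion.
\end{proof}

\section{Heavy parts of measures}

\noindent In this section and the next we fix $Y\subset E$ as in
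Corollary~\ref{th-bad-compactum}, with the metric $d(y,z)=|y-z|$. Balls are
taken in~$Y$. Let $M$ be the compactum of positive measures on $Y$ of mass
at most~$1$. We first build operators that cut a measure down to boundedly
many small balls. The point of the following lemma is that none of its
bounds depends on the radius of these balls.

\begin{lemma}\label{th-heavy}
Let $n\ge2$ be an integer, let $N=4n^n$, and let $\eta>0$. There is a map
$T\colon M\to M$ such that, for all $\mu,\nu\in M$, $y\in Y$ and
$s\in[0,1]$:
\begin{itemize}
\item[(i)] $T\mu\le\mu$ and $T\delta_y=\delta_y$;
\item[(ii)] $\|T\mu-T\nu\|\le N\|\mu-\nu\|$;
\item[(iii)] $T\mu$ is concentrated on a union of $N$ closed balls of
radius~$\eta$;
\item[(iv)] $\|T(s\mu+(1-s)\nu)-sT\mu-(1-s)T\nu\|\le9/n$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $\phi(t)=\min(1,\max(0,2-t))$ and $\psi(t)=\min(1,\max(0,2t-1))$. For
$i=1,\dotsc,n$ put $r_i=8^{i-n-1}\eta$ and
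\[
w_\mu^i(y)=\psi\left(n^i\int\phi\left(\frac{d(y,z)}{r_i}\right)d\mu(z)\right).
\]
Define $w_\mu=\frac1n\sum_iw_\mu^i$, and let $T\mu=w_\mu\,\mu$. The function
$w_\mu$ takes values in~$[0,1]$, and it depends continuously on $\mu$ in the
supremum norm, so $T$ is continuous. Property~(i) is clear, and (ii) follows
from $|w_\mu-w_\nu|\le2n^n\|\mu-\nu\|$.

Let $\sigma\in M$. If $w_\sigma^i(y)>0$, the open ball of radius $2r_i$
about $y$ has $\sigma$-measure greater than $n^{-i}/2$. Among these points
choose a maximal set with mutual distances at least~$4r_i$. The
corresponding balls are disjoint, so
\begin{equation}\label{eq-cover}
\{w_\sigma^i>0\}\text{ is covered by fewer than $2n^i$ open balls of radius
$4r_i$.}
\end{equation}
Since $\sum_i2n^i\le N$, this proves~(iii).

We claim that, for \emph{any} two measures $\sigma,\mu\in M$,
\begin{equation}\label{eq-key}
\int(w_\sigma-w_\mu)_+\,d\mu\le\frac3n.
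\end{equation}
Let $i<n$. A ball $D$ from~\eqref{eq-cover} has diameter at most
$8r_i=r_{i+1}$. Hence, if $\mu(D)\ge n^{-i-1}$, then $w_\mu^{i+1}=1$ on~$D$.
The remaining balls have total $\mu$-measure at most~$2/n$. Therefore
$\int(w_\sigma^i-w_\mu^{i+1})_+\,d\mu\le2/n$, and \eqref{eq-key} follows
from
\[
n(w_\sigma-w_\mu)\le1+\sum_{i<n}(w_\sigma^i-w_\mu^{i+1}).
\]

Finally, let $\sigma=s\mu+(1-s)\nu$. The norm in (iv) is at most
\[
s\int|w_\sigma-w_\mu|\,d\mu+(1-s)\int|w_\sigma-w_\nu|\,d\nu.
\]
By~\eqref{eq-key}, the positive parts of the two differences contribute at
most $3/n$ together. Since $s\mu\le\sigma$, exchanging the roles of the
measures in~\eqref{eq-key} gives
\[
s\int(w_\mu-w_\sigma)_+\,d\mu\le\int(w_\mu-w_\sigma)_+\,d\sigma\le\frac3n,
\]
and likewise for~$\nu$. This proves~(iv).
\end{proof}

We now fix the parameters. Let $\Lambda_0=1$ and, recursively for $j\ge1$,
\[
n_j=9\cdot2^j\Lambda_{j-1},\qquad N_j=4n_j^{n_j},\qquad
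\Lambda_j=N_j\Lambda_{j-1}.
\]
Only afterwards we choose the radii, as $\eta_j=2^{-j}/(N_jN_{j+1})$. Both
$N_j$ and $1/\eta_j$ increase with~$j$. Let $T_j$ be the map of
Lemma~\ref{th-heavy} for $n_j$ and~$\eta_j$. Its error in~(iv) is at most
$2^{-j}/\Lambda_{j-1}$.

\begin{definition}
A measure $\mu\in M$ is \new{thin} if, for every $j\ge1$, it is concentrated
on a union of $N_j$ closed balls of radius~$\eta_j$.
\end{definition}

Although $E$ is not locally convex, thin measures have barycentres.

\begin{lemma}\label{th-barycentre}
There is a map $\beta$ from the space of thin measures to $E$ such that
$\beta(\delta_y)=y$ for all $y\in Y$.
\end{lemma}
\begin{proof}
A \emph{$j$-decomposition} of $\mu$ consists of points
$y_1,\dotsc,y_{N_j}\in Y$ and measures $\mu_i\in M$ with $\sum_i\mu_i=\mu$,
where $\mu_i$ is concentrated on the closed ball of radius $\eta_j$
about~$y_i$. Its \emph{value} is $\sum_i\|\mu_i\|y_i$. A thin measure has a
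$j$-decomposition for every~$j$.

Consider a $j$-decomposition $(y_i,f_i\mu)_i$ and an $l$-decomposition
$(y'_k,f'_k\mu)_k$, where $l\in\{j,j+1\}$. Their values differ by
\[
\sum_{i,k}t_{ik}(y_i-y'_k),\qquad t_{ik}=\int f_if'_k\,d\mu\in[0,1].
\]
If $t_{ik}>0$ the two balls meet, so the difference has F-norm at most
$2N_jN_{j+1}\eta_j=2^{1-j}$. Hence the values converge, as $j\to\infty$, to
a point $\beta(\mu)\in E$ that does not depend on the decompositions. The
value of any $j$-decomposition is within $2^{2-j}$ of~$\beta(\mu)$. Clearly
$\beta(\delta_y)=y$.

Let $\mu^m\to\mu$ be thin measures. Fix~$j$, and take a $j$-decomposition of
each~$\mu^m$. By compactness of $Y$ and~$M$, every subsequence has a further
subsequence along which these converge to a $j$-decomposition of~$\mu$, and
then their values converge too. Therefore
$\limsup_m|\beta(\mu^m)-\beta(\mu)|\le2^{3-j}$ for every~$j$.
\end{proof}

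\section{A pair of convex sets}

\noindent The set $K$ will be the inverse limit of the maps~$T_j$. The
larger set $A$ is obtained by allowing fresh mass to enter at every step of
the inverse sequence.

\begin{definition}
Let $A$ be the set of pairs $(x,b)$ of sequences $x=(x_j)_{j\ge0}$ and
$b=(b_j)_{j\ge1}$ in $M$ such that, for all $j\ge1$,
\begin{equation}\label{eq-A}
x_{j-1}=T_jx_j+b_j,\qquad\|x_j\|+\|b_1\|+\dotsb+\|b_j\|\le1.
\end{equation}
Let $K\subset A$ be the subset where $b=0$. With the product topology, both
are compacta.
\end{definition}

\begin{observation}\label{th-downward}
Let $M_l$ be the set of $(x_l,b_1,\dotsc,b_l)\in M^{l+1}$ of total mass at
most~$1$. For a point of~$M_l$, the equations in~\eqref{eq-A} define
$x_{l-1},\dotsc,x_0$ continuously, and the inequalities in~\eqref{eq-A} hold
for $j\le l$, because $T_j$ does not increase mass. If $x_l$ is replaced by
$x'_l$ and the $b_j$ are kept, then Lemma~\ref{th-heavy}(ii) gives
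\[
\Lambda_k\|x_k-x'_k\|\le\Lambda_l\|x_l-x'_l\|\qquad(k\le l).
\]
\end{observation}

Let $L$ be the vector space of all pairs $(x,b)$ of sequences of finite
signed measures on~$Y$, modulo the subspace of the pairs $(x,0)$ such that
$\Lambda_j\|x_j\|\to0$.

\begin{lemma}\label{th-convex}
The natural function $A\to L$ is injective, the images of $A$ and $K$ are
convex, and convex combinations are continuous in the topology of~$A$.
\end{lemma}
\begin{proof}
Injectivity follows by letting $l\to\infty$ in
Observation~\ref{th-downward}. Take $(x,b)$ and $(x',b')$ in~$A$, and
$s\in[0,1]$. Put
\[
u_j=sx_j+(1-s)x'_j,\qquad c_j=sb_j+(1-s)b'_j.
\]
Then $(u_l,c_1,\dotsc,c_l)\in M_l$. Let $z^l_l=u_l$, and let
$z^l_{l-1},\dotsc,z^l_0$ be the measures determined by this point of~$M_l$.
We have
\[
z^{l+1}_l-z^l_l=T_{l+1}u_{l+1}-sT_{l+1}x_{l+1}-(1-s)T_{l+1}x'_{l+1},
\]
which has norm at most $2^{-l-1}/\Lambda_l$. By
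Observation~\ref{th-downward},
\[
\Lambda_k\|z^{l+1}_k-z^l_k\|\le2^{-l-1}\qquad(k\le l).
\]
Hence $z_k=\lim_lz^l_k$ exists in norm, uniformly in $s$, $(x,b)$ and
$(x',b')$. In particular $z_k$ depends continuously on these data. The
conditions~\eqref{eq-A} pass to the limit, so $(z,c)\in A$. Moreover
$\Lambda_k\|z_k-u_k\|\le2^{-k}$, so $(z,c)$ and $(u,c)$ represent the same
element of~$L$. If $b=b'=0$, then $(z,c)\in K$.
\end{proof}

\begin{theorem}\label{th-pair}
There are compact convex sets $K\subset A$ in an F-space such that $A$ is an
AR and $K$ is not.
\end{theorem}
\begin{proof}
By Lemmas~\ref{th-convex} and~\ref{th-embedding}, we may regard the sets
$K\subset A$ above as compact convex subsets of an F-space.

Define $\rho_l\colon A\to A$ by keeping $x_0,\dotsc,x_l$ and
$b_1,\dotsc,b_l$, replacing $b_{l+1}$ by~$x_l$, and setting all the other
coordinates to zero. Since $T_j0=0$, the conditions~\eqref{eq-A} still hold.
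The maps $\rho_l$ converge uniformly to the identity, and $\rho_l$ factors
through~$M_l$, which is an AR. By Lemmas~\ref{th-factor}
and~\ref{th-admissible}, $A$ is an AR.

If $(x,0)\in K$, then $x_0\le x_{j-1}=T_jx_j$ for every $j\ge1$, so $x_0$ is
thin. Thus we have maps
\[
Y\to K,\quad y\mapsto\bigl((\delta_y,\delta_y,\dotsc),0\bigr),
\qquad\qquad K\to E,\quad(x,0)\mapsto\beta(x_0),
\]
whose composite is the inclusion of $Y$ in~$E$. By the choice of~$Y$, the
set $K$ is not an ANR.
\end{proof}

\section{Compact convex sets}

\noindent From now on we need only the statement of Theorem~\ref{th-pair}.
Fix such a pair $K\subset A$ in an F-space~$F$. We begin with the
topological invariant that will recover $X$ from~$K_X$.

\begin{definition}
A point of a metrizable space $Z$ is \new{regular} if it has an open
neighbourhood that is an ANR, and \new{singular} otherwise. The singular
points form a closed set~$\Sing Z$. The \new{core} of~$Z$, written
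$\Core Z$, is the set of points every neighbourhood of which contains a
whole connected component of~$\Sing Z$.
\end{definition}

\begin{observation}\label{th-product}
The core is contained in~$\Sing Z$, and both are preserved by
homeomorphisms. The regular points form an ANR. A point of a product
$Z_1\times Z_2$ is regular if and only if both its coordinates are, because
products and retracts of ANRs are ANRs.
\end{observation}

Consider the cone over $A\times[0,1]$,
\[
\Gamma=\{(s,sa,v):a\in A,\ 0\le v\le s\le1\}\subset\R\times F\times\R,
\]
and, for $c\ge2$, the bevelled cone $\Gamma_c\subset\Gamma$ consisting of
the points
\[
\bigl(s,\ (s-h)k+ha,\ v\bigr)
\]
where $k\in K$, $a\in A$, $0\le v\le s\le1$ and
$0\le h\le\min\bigl(s,\,c(1-s)\bigr)$. Both sets are compact. They are
convex because $K$ and $A$ are convex and the constraints on $(s,h,v)$ are
linear. They coincide in the region $s\le c/(1+c)$, while the face $s=1$ of
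$\Gamma_c$ is a copy of~$K\times[0,1]$.

Let $X\subset Q$ be a compactum, and let $P(X)\subset P(Q)$ be its space of
probability measures. Choose a sequence $\xi=(\xi_n)_{n\ge1}$ in $X$ that
visits every non-empty open subset of $X$ infinitely often, and numbers
$c_n\ge2$ tending to infinity. We write the points of
$P(Q)\times\Gamma^\N$ as $p=\bigl(m,(s_n,u_n,v_n)_{n\ge1}\bigr)$. This
product is a compact convex subset of the F-space
$\R^\N\times(\R\times F\times\R)^\N$, which does not depend on~$X$.

\begin{definition}
With the notation above, let
\begin{align*}
J(\xi)&=\Bigl\{p\in P(X)\times\Gamma^\N:
  m\ge\textstyle\sum_ns_n\delta_{\xi_n}\Bigr\},\\
K(\xi,c)&=\bigl\{p\in J(\xi):(s_n,u_n,v_n)\in\Gamma_{c_n}
  \text{ for all }n\bigr\}.
\end{align*}
These are compact convex sets. We identify $x\in X$ with the point
$(\delta_x,0,0,\dotsc)$ of~$K(\xi,c)$.
\end{definition}

\begin{observation}\label{th-null}
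On $J(\xi)$ we have $\sum_ns_n\le1$, so the open sets $\{s_n>\frac12\}$ are
pairwise disjoint, and they miss~$X$. If $s_n\ge\sigma$ at a point, then
$\|m-\delta_{\xi_n}\|\le2(1-\sigma)$ and $s_i\le1-\sigma$ for all $i\ne n$.
Consequently, whenever $\sigma_n\to1$, the greatest distance from $\xi_n$ of
a point of $\{s_n\ge\sigma_n\}$ tends to zero.
\end{observation}

\begin{lemma}\label{th-J}
The set $J(\xi)$ is an AR.
\end{lemma}
\begin{proof}
Since $A$ is admissible, there is a map $f\colon A\to A$, as close as we
wish to the identity, with values in a finite-dimensional subspace
$V\subset F$. Map $J(\xi)$ to itself by keeping~$m$, applying
$(s,sa,v)\mapsto(s,sf(a),v)$ to the first $l$ coordinates in~$\Gamma$, and
setting the others to zero. For suitable $l$ and~$f$, this map is as close
as we wish to the identity. It factors through the intersection of $J(\xi)$
with the locally convex space $\R^\N\times(\R\times V\times\R)^l$, which is
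an AR. Conclude by Lemmas~\ref{th-factor} and~\ref{th-admissible}.
\end{proof}

\begin{lemma}\label{th-singular}
For every~$n$, the set $K(\xi,c)$ has a singular point with $s_n=1$.
\end{lemma}
\begin{proof}
Suppose not. By compactness, for all small $\delta>0$ the convex open subset
\[
C=\{p\in K(\xi,c):s_n>1-\delta\}
\]
consists of regular points, so it is an ANR. Let $e\colon K\to C$ send $k$
to the point with $m=\delta_{\xi_n}$, with $n$-th coordinate $(1,k,0)$, and
with all other coordinates zero. By Lemma~\ref{th-factor}, $e$ is
approximable in~$C$. Projecting to the coordinate~$u_n$, we get points
$p_i\in C$ and a finite partition of unity $\{\lambda_i\}_i$ on $K$ such
that
\[
\Bigl|k-\sum_i\lambda_i(k)\,u_n(p_i)\Bigr|<\delta\qquad(k\in K).
\]
By the definition of~$\Gamma_{c_n}$, we can write
$u_n(p_i)=(s-h)k_i+ha_i$, with $k_i\in K$, $a_i\in A$, $1-s<\delta$ and
$0\le h\le c_n\delta$. Hence $u_n(p_i)-k_i\in(1+2c_n)\delta B$, where $B$ is
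the convex hull of $A\cup-A$. As $B$ is convex,
\[
\sum_i\lambda_i(k)\,u_n(p_i)-\sum_i\lambda_i(k)\,k_i\in(1+2c_n)\delta B
\qquad(k\in K).
\]
As $B$ is also compact, the diameter of $(1+2c_n)\delta B$ tends to zero
with~$\delta$. So the identity of $K$ is approximable in~$K$. By
Lemma~\ref{th-admissible} $K$ is an AR, a contradiction.
\end{proof}

\begin{lemma}\label{th-core}
The core of $K(\xi,c)$ is $X$.
\end{lemma}
\begin{proof}
Let $D_n=\{p\in J(\xi):s_n\ge c_n/(1+c_n)\}$ and $D=X\cup\bigcup_nD_n$. By
Observation~\ref{th-null}, $D$ is closed. Outside $D$ the sets $K(\xi,c)$
and $J(\xi)$ coincide, so Lemma~\ref{th-J} shows that the singular set $S$
of $K(\xi,c)$ is contained in~$D$. Therefore
\[
S_n=S\cap D_n=S\cap\{s_n>\tfrac12\}
\]
is open and closed in~$S$. It is non-empty by Lemma~\ref{th-singular}, so it
contains a component of~$S$. By Observation~\ref{th-null} and the choice
of~$\xi$, every neighbourhood of a point of $X$ contains some~$S_n$. Hence
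$X$ is contained in the core.

It remains to show that no point $p\in S_n$ belongs to the core. The only
constraint on the coordinate $v_n$ is $0\le v_n\le s_n$. So the open subset
$\{s_n>\frac12\}$ of $K(\xi,c)$ is the product of a space with $[0,1]$, the
last coordinate being~$v_n/s_n$. By Observation~\ref{th-product}, through
each point of $S_n$ there is a segment in $S_n$ along which $v_n$ runs over
the interval $[0,s_n]$, of length greater than~$\frac12$. Hence the
neighbourhood
\[
\{s_n>\tfrac12\}\cap\{|v_n-v_n(p)|<\tfrac14\}
\]
of $p$ contains no component of~$S$.
\end{proof}

The next two lemmas show that the choices of $c$ and $\xi$ do not matter.

\begin{lemma}\label{th-change-c}
If $c$ and $c'$ are two sequences as above, there is a homeomorphism
$K(\xi,c)\to K(\xi,c')$ that is the identity on~$X$.
\end{lemma}
\begin{proof}
Fix~$n$. Every $p\in J(\xi)$ can be written as
\[
p=se+(1-s)q,\qquad e,q\in J(\xi),\quad s_n(e)=1,\quad s_n(q)=0.
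\]
Here $s=s_n(p)$, the point $e$ is unique if $s>0$, and $q$ is unique if
$s<1$. In other words, $J(\xi)$ is the topological join of its compact faces
$\{s_n=1\}$ and $\{s_n=0\}$. Suppose $s>\frac12$, and let
$t=(1-s)/s\in[0,1)$. The constraints with index different from $n$ then hold
automatically, so $p\in K(\xi,c)$ if and only if
\begin{equation}\label{eq-membership}
u_n(e)\in(1-\lambda)K+\lambda A\quad\text{for some }
0\le\lambda\le\min(1,c_nt).
\end{equation}

Let $t_n=3/(2\min(c_n,c'_n))\le\frac34$. Take the increasing homeomorphism
$\tau_n$ of $[0,1)$ that is multiplication by $c_n/c'_n$ on $[0,1/c_n]$, is
affine on $[1/c_n,t_n]$, and is the identity on $[t_n,1)$. Then
\[
\min\bigl(1,c'_n\tau_n(t)\bigr)=\min(1,c_nt).
\]
Replacing $t$ by $\tau_n(t)$, with $e$ and $q$ unchanged, defines a
homeomorphism of $J(\xi)$ supported in $\{s_n\ge1/(1+t_n)\}$. By
Observation~\ref{th-null}, these supports are pairwise disjoint, they
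miss~$X$, and their diameters tend to zero. So the homeomorphisms obtained
for the various $n$ combine into a single homeomorphism of~$J(\xi)$, which
fixes $X$ pointwise. It also fixes the points where all $s_n\le\frac12$, and
these belong to both $K(\xi,c)$ and~$K(\xi,c')$. By~\eqref{eq-membership},
it carries $K(\xi,c)$ onto~$K(\xi,c')$.
\end{proof}

\begin{lemma}\label{th-change-xi}
Let $g\colon X\to X'$ be a homeomorphism between compacta in~$Q$, and let
$(\xi,c)$ and $(\xi',c')$ be choices as above for $X$ and~$X'$. Then $g$
extends to a homeomorphism $K(\xi,c)\to K(\xi',c')$.
\end{lemma}
\begin{proof}
There is a permutation $\pi$ of the indices such that the distance between
$g(\xi_n)$ and $\xi'_{\pi(n)}$ tends to zero. It is built back and forth: at
step $k$ we take the least unused index, on the two sides alternately, and
we match it with an unused index on the other side so that this distance is
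less than~$1/k$. This is possible because $g(\xi)$ and $\xi'$ visit every
non-empty open subset of $X'$ infinitely often.

Define $G\colon J(\xi)\to J(\xi')$ by moving the $n$-th coordinate in
$\Gamma$ to position~$\pi(n)$, and replacing $m$ by
\[
g_*m+\sum_ns_n\bigl(\delta_{\xi'_{\pi(n)}}-\delta_{g(\xi_n)}\bigr).
\]
If $m=\sum_ns_n\delta_{\xi_n}+\nu$ with $\nu\ge0$, the new measure is
$\sum_ns_n\delta_{\xi'_{\pi(n)}}+g_*\nu$. So $G$ is a bijection, and it
extends~$g$. For a continuous function $f$ on~$X'$, the series
$\sum_ns_n\bigl(f(\xi'_{\pi(n)})-f(g(\xi_n))\bigr)$ converges uniformly
on~$J(\xi)$, since $\sum_ns_n\le1$ and the differences tend to zero. Hence
$G$ is continuous, and therefore a homeomorphism. It carries $K(\xi,c)$ onto
$K(\xi',c'')$, where $c''_{\pi(n)}=c_n$. Now apply Lemma~\ref{th-change-c}.
\end{proof}

\begin{theorem}\label{th-main}
There is a compact convex subset $\Omega$ of an F-space with the following
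property. To each compactum $X\subset Q$ one can assign an
infinite-dimensional compact convex set $K_X\subset\Omega$, containing a
copy of~$X$, so that:
\begin{itemize}
\item[(i)] every homeomorphism $K_X\to K_{X'}$ carries $X$ onto~$X'$;
\item[(ii)] every homeomorphism $X\to X'$ extends to a homeomorphism
$K_X\to K_{X'}$;
\item[(iii)] $X\mapsto K_X$ is a Borel function between the hyperspaces of
compact subsets of $Q$ and of~$\Omega$.
\end{itemize}
In particular, $K_X$ and $K_{X'}$ are homeomorphic if and only if $X$ and
$X'$ are.
\end{theorem}
\begin{proof}
Let $\Omega=P(Q)\times\Gamma^\N$ and $c_n=n+1$. By the selection theorem of
Kuratowski and Ryll-Nardzewski~\cite[Theorem~12.13]{Kec95}, there are Borel
functions $X\mapsto\xi_n(X)\in X$ whose values are dense in~$X$. Repeat each
of them infinitely often, and put $K_X=K(\xi(X),c)$. This set is
infinite-dimensional, since the coordinates $s_n$ are independent on it.
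Property~(i) is Lemma~\ref{th-core}, and (ii) is Lemma~\ref{th-change-xi}.

For~(iii), fix for each $l$ a countable dense subset of the set of
$(s_n,u_n,v_n)_{n\le l}\in\prod_{n\le l}\Gamma_{c_n}$ with
$\sum_{n\le l}s_n\le1$. Complete each of its elements to a point of $K_X$ by
setting the other coordinates in $\Gamma$ to zero and
\[
m=\sum_{n\le l}s_n\delta_{\xi_n(X)}+\Bigl(1-\sum_{n\le l}s_n\Bigr)\nu,
\]
where $\nu$ ranges over the finite rational convex combinations of the
measures~$\delta_{\xi_i(X)}$. This gives countably many Borel functions of
$X$ whose values are dense in~$K_X$. Hence, for every open
$U\subset\Omega$, the set of $X$ such that $K_X$ meets $U$ is Borel.
\end{proof}

Recall that an orbit equivalence relation of a Borel action of a Polish
group is \new{complete} if every other such relation is Borel reducible to
it.

\begin{fact}[\cite{Zi16}]\label{th-zielinski}
The homeomorphism relation on the compact subsets of $Q$ is Borel
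bireducible with a complete orbit equivalence relation.
\end{fact}

\begin{corollary}\label{th-complexity}
The homeomorphism relation on the compact convex subsets of $\Omega$ is
Borel bireducible with a complete orbit equivalence relation. The
infinite-dimensional ones among them fall into continuum many topological
types.
\end{corollary}
\begin{proof}
The compact convex subsets form a closed subset of the hyperspace
of~$\Omega$. Theorem~\ref{th-main} reduces the relation of
Fact~\ref{th-zielinski} to ours, and any topological embedding of $\Omega$
in $Q$ gives a reduction in the other direction. The last assertion holds
because there are continuum many topological types of compacta.
\end{proof}

We close by looking at the smallest case of the construction, where the
familiar properties of the Hilbert cube are already lost.

\begin{example}\label{ex-rigid}
Let $X$ consist of a single point~$x$. By Theorem~\ref{th-main}(i), every
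homeomorphism of $K_X$ onto itself fixes~$x$. In particular $K_X$ is not
topologically homogeneous. Yet a non-empty open part of it is
indistinguishable from a Hilbert cube. Indeed $K_X$ agrees with $J(\xi)$
outside the closed set $D$ of Lemma~\ref{th-core}, which misses the points
with $s_1=\frac12$, and $J(\xi)$ is homeomorphic to $Q$ by Lemma~\ref{th-J}
and the theorem of Dobrowolski and Toru\'nczyk quoted in the introduction.

Moreover, $K_X$ is not homeomorphic to any product $Z_1\times Z_2$ in which
both factors have more than one point. For the factors would be connected
compacta. By Observation~\ref{th-product}, each component of
$\Sing(Z_1\times Z_2)$ would contain a set of the form $\{z_1\}\times Z_2$
or $Z_1\times\{z_2\}$. The diameters of the components would then be bounded
away from zero, and the core would be empty, contrary to
Lemma~\ref{th-core}. The same argument applies to every~$X$: none of the
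sets $K_X$ is homeomorphic to its own square, or to its product with an
interval.
\end{example}

\end{document}
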